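\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rema}[prop]{Remark}

\def\rH{{\mathrm H}}
\def\cO{{\mathcal O}}
\def\cX{{\mathcal X}}
\def\cB{{\mathcal B}}
\def\bP{{\mathbb P}}
\def\bF{{\mathbb F}}
\def\Mor{\mathrm{Mor}}
\def\Sec{\mathrm{Sec}}
\def\Sing{\mathrm{Sing}}
\def\len{\operatorname{length}}

\title[Manin's conjecture over higher-dimensional function fields]{On Manin's conjecture for hypersurfaces\\ over higher-dimensional function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We develop a circle method over the function field of a projective variety of any dimension over a finite field, and we prove a version of Manin's conjecture for hypersurfaces of low degree over such fields. The number of variables we need does not depend on the height. We also show that if $X\subset\bP^{n-1}$ is a smooth hypersurface of degree $d$, in characteristic $0$ or $>d$, and $n>2(12d^2)^m$, then the space of morphisms $\bP^m\to X$ of any given positive degree is irreducible of the expected dimension. Our proofs replace Dirichlet approximation by the combinatorics of initial ideals.
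\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Manin's conjecture describes how the number of rational points on a Fano variety grows with the height, and it expresses the leading constant through local densities (\cite{FMT,BM,Peyre}). For hypersurfaces of low degree over $\mathbb Q$, it follows from Birch's work on the circle method \cite{Birch}. The same method works over $\bF_q(t)$ by \cite{Lee}. There it has a geometric meaning as well: Browning and Vishe \cite{BV} used it to show that on a smooth hypersurface $X$ of low degree, rational curves of any given degree form an irreducible family of the expected dimension.

Both questions make sense over a base of dimension $m\geq2$, where heights and their zeta functions were studied by Wan \cite{Wan}. Fix a form $F$ of degree $d$ in $n$ variables, defining a hypersurface $X$. How many solutions does $F=0$ have in polynomials of degree at most $e$ in $m$ variables over $\bF_q$, as $e\to\infty$? Is the scheme $\Mor_e(\bP^m,X)$ of morphisms of degree $e$ irreducible of the expected dimension for every $e$? For $m=2$, Browning and Yamagishi \cite{BY} proved irreducibility and computed the dimension under a lower bound for $n$ which grows with $e$. For a fixed $X$, this covers finitely many degrees.

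In this paper we answer both questions, for every $m$, under lower bounds for $n$ which are independent of $e$. Our counting theorem applies to any smooth projective base, and it allows the coefficients of $F$ to vary over the base.

The difficulty lies in the dissection into major and minor arcs. In one variable every frequency is close to a fraction, and the degree of the denominator controls both the number of such frequencies and the size of the exponential sum. In several variables the role of the denominator is played by an ideal, which need not be principal and need not come from a finite subscheme. We show that one numerical invariant of this ideal still controls both quantities, with constants independent of $e$.

\subsection{The main results}

Let $d\geq2$ and let $k=\bF_q$ have characteristic $>d$. Let $S$ be a smooth geometrically integral projective variety over $k$ of dimension $m\geq1$. We fix a finite surjective morphism $\pi:S\to\bP^m$, an integer $c_0\geq0$, and a surjection
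\begin{equation}\label{eq:generators}
\cO_{\bP^m}(-c_0)^{\oplus\gamma}\longrightarrow\pi_*\cO_S ,
\end{equation}
and we put $L=\pi^*\cO(1)$. Such data exist by Noether normalization. When $S=\bP^m$ we take $\pi=\mathrm{id}$, $c_0=0$ and $\gamma=1$.

\begin{defi}
A \emph{smooth hypersurface fibration} of degree $d$ over $S$ is a smooth divisor $\cX\subset S\times\bP^{n-1}$ defined by a form $F(x_1,\dots,x_n)$ of degree $d$ with coefficients in $\rH^0(S,L^a)$, for some $a\geq0$. Fibers of $\cX\to S$ may be singular. Put
\[
s_0=2^dd^2\gamma(m+1)(12md^2)^m .
\]
We say $\cX$ has \emph{many variables} if
\[
n\geq
\begin{cases}
s_0+4m+2&\text{when }a=0,\\
s_0^{d-1}+4m+2&\text{when }a>0.
\end{cases}
\]
\end{defi}

Define the expected dimension
\[
\mu(e)=n\dim\rH^0(S,L^e)-\dim\rH^0(S,L^{de+a}).
\]
For a closed point $v\in S$, let $(\cO_v,\mathfrak m_v)$ be the completed local ring and let $q_v=\#k(v)$. We fix a trivialization of $L$ over each $\cO_v$, and we set
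\[
\sigma_v=\lim_{i\to\infty}\frac{\#\{x\in(\cO_v/\mathfrak m_v^i)^n\mid F(x)=0\}}{\#(\cO_v/\mathfrak m_v^i)^{n-1}},
\qquad
\tau_v=(1-q_v^{-1})\frac{\#\cX_v^{\mathrm{sm}}(k(v))}{q_v^{n-2}} .
\]
Here $\cX_v^{\mathrm{sm}}$ is the smooth locus of the fiber. We will see that when $\cX$ has many variables, the limits $\sigma_v$ exist and both $\prod_v\sigma_v$ and $\prod_v\tau_v$ converge absolutely to positive numbers.

Suppose first that $S=\bP^m$, with function field $K=\bF_q(t_1,\dots,t_m)$. A point $x\in\bP^{n-1}(K)$ is represented by forms on $\bP^m$ of equal degree and without a common factor. This degree is the height $\mathrm{ht}(x)$.

\begin{theo}\label{theo:points}
Let $m\geq2$, let $\cX\to\bP^m$ be a smooth hypersurface fibration with many variables, and let $X$ be its generic fiber. Then
\[
\#\{x\in X(K)\mid \mathrm{ht}(x)=e\}=\frac{q^{\mu(e)}}{q-1}\Big(\prod_v\sigma_v+O(q^{-e/3})\Big).
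\]
\end{theo}

When $m\geq2$, a rational point need not extend to a section, and sections have their own leading constant. Let $\Sec(\cX/S,e)(k)$ be the set of sections of $\cX\to S$ which pull $\cO_{\bP^{n-1}}(1)$ back to a line bundle isomorphic to $L^e$.

\begin{theo}\label{theo:sections}
Let $\cX\to S$ be a smooth hypersurface fibration with many variables. Then
\[
\lim_{e\to\infty}\frac{\#\Sec(\cX/S,e)(k)}{q^{\mu(e)}}=\frac1{q-1}\prod_v\tau_v .
\]
\end{theo}

This product has the shape of Peyre's Tamagawa number, with closed points of $S$ in place of the places of a global field. Both theorems are deduced from Theorem~\ref{theo:circle}, which also allows congruence conditions.

For the geometry of the moduli space, a number of variables polynomial in $d$ is enough:

\begin{theo}\label{theo:geometry}
Let $m\geq1$ and let $X\subset\bP^{n-1}$ be a smooth hypersurface of degree $d\geq2$ over an algebraically closed field of characteristic $0$ or $>d$. Assume that
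\[
n>2(12d^2)^m .
\]
Then for every $e\geq1$, the scheme $\Mor_e(\bP^m,X)$ is a nonempty irreducible local complete intersection of dimension
\[
n\binom{e+m}{m}-\binom{de+m}{m}-1 .
\]
\end{theo}

\begin{rema}
If $n<d^m$, the expected dimension tends to $-\infty$ with $e$. On the other hand, the Fermat hypersurface contains an $m$-plane once $n\geq2m+2$, so it receives morphisms from $\bP^m$ of every degree. Thus the exponent $2m$ of $d$ in Theorem~\ref{theo:geometry} cannot be lowered below $m$. We do not claim that our thresholds are optimal. In particular, we have not removed the dependence of $s_0$ on $\gamma$.
\end{rema}

\subsection{The method of proof}

Take $S=\bP^m$ and $a=0$ for simplicity. By orthogonality, the number of solutions is a sum of exponential sums indexed by the linear functionals $\alpha$ on forms of degree $de$. To $\alpha$ we attach its apolar ideal, and we let $r(\alpha)$ be the maximum of the Hilbert function of the quotient ring. The argument has three parts:
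\begin{enumerate}
\item counting functionals of given rank;
\item bounding singular loci; and
\item evaluating the major arcs and removing base points.
\end{enumerate}

\subsubsection*{Counting functionals of given rank}
Once the initial ideal of the apolar ideal is known, $\alpha$ is determined by its values on $O_m(r(\alpha))$ monomials. Only a small part of the initial ideal is needed, so there are $q^{O_m(r)}$ functionals of rank $r$, uniformly in $e$ (Proposition~\ref{prop:count}). This takes the place of counting fractions with a denominator of given degree.

\subsubsection*{Singular loci}
We find $\gg r(\alpha)$ monomials $w$ of degree $e$ such that $w^{d-1}$ lies outside the initial ideal. Comparing leading terms then shows that the singular locus of $\alpha\circ F$ has codimension $\gg n\,r(\alpha)$ (Proposition~\ref{prop:singular}). For large $n$, the resulting cancellation outweighs the number of functionals.

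\subsubsection*{Major arcs and base points}
A functional whose rank is small compared to $e$ factors through a finite subscheme of $S$. These functionals produce the Euler product. To pass to sections, we show that any values of the first $m+1$ coordinates have at most a constant times the expected number of completions to a solution. This reduces the problem of base points to a question about independent random sections.

\subsection{Related work}

\subsubsection*{The circle method over global function fields}
Besides \cite{Lee,BV}, see Browning--Sawin \cite{BS} for improved ranges and Hase-Liu \cite{HL} for base curves of higher genus. Treating minor arcs through singular loci and Katz's estimate \cite{Katz} is the approach of Sawin \cite{Sawin}, and we follow it in the proof of Theorem~\ref{theo:geometry}. These papers concern a one-dimensional base. We know of no earlier asymptotic formula as $e\to\infty$ for an arbitrary smooth hypersurface of low degree when $m\geq2$.

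\subsubsection*{Subvarieties of hypersurfaces}
Rational curves on general hypersurfaces are treated in \cite{RY}, and linear spaces on all smooth hypersurfaces of low degree in \cite{HMP}. The dimension count in the second half of Proposition~\ref{prop:singular} is of the kind used in the latter paper. The closest predecessor of Theorem~\ref{theo:geometry} is \cite{BY}.

\subsubsection*{Apolarity and sieves}
Apolar ideals are studied at length in \cite{IK}. The uniqueness argument in Proposition~\ref{prop:count} is the mechanism behind the Berlekamp--Massey--Sakata algorithm \cite{Sakata}. Proposition~\ref{prop:finite} is a known consequence of Gotzmann's theorem; see \cite{BB}. Our treatment of base points follows Poonen's closed point sieve \cite{Poonen}.

\section{Preliminaries}

\noindent
{\bf Notation:}
We fix a nontrivial additive character $\psi$ of $k=\bF_q$. Let $R=k[y_0,\dots,y_m]$, with graded pieces $R_j$ and the lexicographic order on monomials. For a monomial $\nu$, we write $\lfloor\nu/b\rfloor$ for the monomial obtained by dividing each exponent by $b$ and rounding down. The length of a finite scheme is its degree over the ground field.

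For a form $f$ on a vector space, $\Sing(f)$ is the cone where $df$ vanishes, taken over $\overline k$, and $c(f)$ is its codimension. We will often use that a closed cone has codimension $\geq c$ if and only if it meets some $c$-dimensional linear subspace only at the origin.

\subsection{Exponential sums}

The following estimates are standard.

\begin{lemm}\label{lemm:weyl}
Assume that $\bF_q$ has characteristic $>d\geq2$.
\begin{enumerate}
\item A closed subset of $\mathbb A^M$ of codimension $\geq c$, defined by equations of degree $\leq d-1$, contains at most $q^{M-2c/d^2}$ points of $\bF_q^M$.
\item If $f$ is a polynomial of degree $\leq d$ on $\bF_q^N$ with degree $d$ part $f_d$, then
\[
\Big|q^{-N}\sum_{x\in\bF_q^N}\psi(f(x))\Big|\leq q^{-c(f_d)/(2^{d-2}d^2)} .
\]
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Over $\overline k$, the zero set of $c$ general linear combinations of the equations has pure codimension $c$ and degree $\leq(d-1)^c$. An affine algebraic set over $\overline k$ of pure dimension $\delta$ and degree $\Delta$ has at most $\Delta q^\delta$ points with coordinates in $\bF_q$ (\cite{LR}). It remains to check that $(d-1)/q\leq q^{-2/d^2}$. It suffices to do so when $q$ is replaced by $d+1$, and then it follows from
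\[
\frac2{d^2}\log(d+1)\leq\frac2d\leq\log\frac{d+1}{d-1}.
\]

(2) Let $\widetilde f$ be the $d$-linear form obtained by differencing $f$ exactly $d$ times. After $d-1$ applications of the Cauchy--Schwarz inequality, the $2^{d-1}$-th power of the left hand side is at most the proportion of tuples $(h_1,\dots,h_{d-1})$ lying in the cone
\[
Y=\{\widetilde f(h_1,\dots,h_{d-1},\cdot)=0\}.
\]
Since $\widetilde f(h,\dots,h,\cdot)=(d-1)!\,(df_d)_h$, the cone $Y$ meets the diagonal in $\Sing(f_d)$. Hence $Y$ has codimension $\geq c(f_d)$, and we apply (1).
\end{proof}

When $q\to\infty$ we will use a special case of Katz's theorem instead.

\begin{theo}[{\cite[Theorem 4]{Katz}}]\label{theo:katz}
Let $f$ be a nonzero form of degree $d$ on $\bF_q^N$, where $d$ is prime to $q$. Then
\[
q^{-N}\sum_{x\in\bF_q^N}\psi(f(x))=O_{N,d}(q^{-c(f)/2}).
\]
\end{theo}

\subsection{Hilbert functions}

Let $I\subset R$ be a homogeneous ideal and put $h(j)=\dim(R/I)_j$. A monomial is \emph{standard} if it is not the leading monomial of an element of $I$. Divisors of standard monomials are standard, there are $h(j)$ standard monomials of degree $j$, and they do not change when the ground field is extended.

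\begin{lemm}\label{lemm:density}
The ratio $h(j)/\dim R_j$ is non-increasing in $j$.
\end{lemm}

\begin{proof}
Let $J_j$ be the set of non-standard monomials of degree $j$. Join $\nu\in J_j$ to each $y_i\nu\in J_{j+1}$ by an edge whose weight is the exponent of $y_i$ in $y_i\nu$. The weights at an element of $J_j$ add up to $j+m+1$, and those at an element of $J_{j+1}$ add up to at most $j+1$. So $(j+m+1)\#J_j\leq(j+1)\#J_{j+1}$. Since $(j+m+1)\dim R_j=(j+1)\dim R_{j+1}$, the lemma follows.
\end{proof}

\begin{theo}[Macaulay, Gotzmann; {\cite[Theorems 4.2.10 and 4.3.3]{BH}}]\label{theo:gotzmann}
Suppose that $j\geq1$ and $h(j)\leq j$. Then $h(j+1)\leq h(j)$. If equality holds, then the quotient of $R$ by the ideal generated by $I_j$ has dimension $h(j)$ in every degree $\geq j$.
\end{theo}

\subsection{Finite subschemes}

Let $\omega_1,\dots,\omega_\gamma\in\rH^0(S,L^{c_0})$ be the sections defining \eqref{eq:generators}. We regard $R_j$ as a subspace of $\rH^0(S,L^j)$. Recall that $R_j\to\rH^0(Z,\cO(j))$ is surjective for a finite subscheme $Z\subset\bP^m$ whenever $j\geq\len Z-1$ (\cite[Lemma 2.1]{Poonen}).

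\begin{lemm}\label{lemm:separation}
Let $Z$ be a finite subscheme of $S$, or of $S_{\overline k}$. If $j\geq c_0+\len Z$, then the global sections of $L^j$ surject onto $\rH^0(Z,L^j)$.
\end{lemm}

\begin{proof}
The scheme-theoretic image $Z'$ of $Z$ in $\bP^m$ has length at most $\len Z$, and the $\omega_l$ generate $L^{c_0}|_Z$ over $\cO_{Z'}$. Hence the subspaces $\omega_lR_{j-c_0}$ already span $\rH^0(Z,L^j)$.
\end{proof}

\section{Linear functionals and standard monomials}

In this section we fix an integer $D\geq1$ and study linear functionals on $R_D$.

\begin{defi}
For $\beta\in R_D^\vee$, the \emph{apolar ideal} $I(\beta)$ is given by
\[
I(\beta)_j=\{g\in R_j\mid\beta(gR_{D-j})=0\}
\]
for $j\leq D$, and by $I(\beta)_j=R_j$ for $j>D$. Let $h_\beta$ be the Hilbert function of $R/I(\beta)$ and let $\cB(\beta)$ be the set of standard monomials. The \emph{rank} of $\beta$ is
\[
r(\beta)=\max_jh_\beta(j).
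\]
\end{defi}

The number $h_\beta(j)$ is the rank of the pairing $R_j\times R_{D-j}\to k$ defined by $\beta$. So $h_\beta(j)=h_\beta(D-j)$, and if $\beta\neq0$ then $h_\beta(j)\geq1$ for $0\leq j\leq D$.

\subsection{The number of functionals of given rank}

Put $C_m=2(m+1)(2m)^m$.

\begin{prop}\label{prop:count}
Let $r\geq1$ be an integer. The number of $\beta\in R_D^\vee$ with $r(\beta)\leq r$ is
\begin{enumerate}
\item $O_{D,m}(q^{2^mr})$; and
\item at most $q^{C_mr}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Phi(\beta)$ be the set of monomials $\nu$ of degree $D$ with $\lfloor\nu/2\rfloor\in\cB(\beta)$. We first claim:
\begin{equation}\label{eq:unique}
\text{if $\beta$ and $\beta'$ agree on $\Phi(\beta)\cup\Phi(\beta')$, then $\beta=\beta'$.}
\end{equation}
Otherwise let $\nu$ be the smallest monomial on which they differ, and put $u=\lfloor\nu/2\rfloor$. Then $u$ is standard for neither functional, so there are monic forms $g\in I(\beta)$ and $g'\in I(\beta')$ with leading monomial $u$. The form $gg'\nu/u^2$ is monic with leading monomial $\nu$, and it is killed by both $\beta$ and $\beta'$. As the two functionals agree on all its other monomials, they agree on $\nu$. This contradiction proves \eqref{eq:unique}.

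(1) The exponents of a monomial of degree $D$ have at most $2^m$ possible parity patterns. For a given pattern, $\lfloor\nu/2\rfloor$ has a fixed degree and determines $\nu$. Hence $\#\Phi(\beta)\leq2^mr$. There are $O_{D,m}(1)$ possibilities for $\Phi(\beta)$, so (1) follows from \eqref{eq:unique}.

(2) We enlarge $\Phi(\beta)$ to a set for which there are few possibilities. Put $t=\lfloor D/(2m+2)\rfloor$. For $0\leq i\leq m$, let $O_i$ be the set of monomials $w$ not involving $y_i$ such that
\[
\deg w\leq t,\qquad y_i^tw\in\cB(\beta).
\]
This set is closed under taking divisors. The map $w\mapsto y_i^{t-\deg w}w$ embeds it into the standard monomials of degree $t$, so $\#O_i\leq r$.

Write $\nu^{(i)}$ for the monomial obtained from $\nu$ by setting $y_i=1$, and define
\[
\widetilde\Phi=\{\nu\mid\deg\nu=D,\ \lfloor\nu^{(i)}/2m\rfloor\in O_i\text{ for some }i\}.
\]
This set depends only on $O_0,\dots,O_m$, and it has at most $(m+1)(2m)^mr$ elements. It contains $\Phi(\beta)$. Indeed, given $\nu\in\Phi(\beta)$, choose $i$ such that the exponent of $y_i$ in $\nu$ is at least $D/(m+1)$, and put $w=\lfloor\nu^{(i)}/2m\rfloor$. Then $\deg w\leq D/(2m+2)$, and $y_i^tw$ divides the standard monomial $\lfloor\nu/2\rfloor$. So $w\in O_i$.

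Finally we count the possibilities for $O_i$. If it is nonempty, list its elements by a breadth-first search starting from $1$, and record for each element $w$ which of the $m$ monomials $y_jw$, $j\neq i$, belong to $O_i$. This string of at most $mr$ bits, padded with zeros, determines $O_i$. So there are at most $2^{mr}+1\leq2^{(m+1)r}$ possibilities. By \eqref{eq:unique}, the number of functionals is at most
\[
2^{(m+1)^2r}q^{(m+1)(2m)^mr}\leq q^{C_mr}. \qedhere
\]
\end{proof}

\subsection{Standard powers}

\begin{prop}\label{prop:powers}
Let $e\geq1$, put $j_0=(d-1)e+m(d-2)$, and assume that
\begin{equation}\label{eq:range}
\min\{j_0,D-j_0\}\geq\frac D{2d}.
\end{equation}
For $\beta\in R_D^\vee$, let $A$ be the set of monomials $w$ of degree $e$ with $w^{d-1}\in\cB(\beta)$. Then
\[
\#A\geq\frac{r(\beta)}{(6d^2)^m}.
\]
\end{prop}

\begin{proof}
Let $\nu$ be a monomial of degree $j_0$. The degree of $\lfloor\nu/(d-1)\rfloor$ is at least
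\[
\frac{j_0-(m+1)(d-2)}{d-1}>e-1 .
\]
So $\nu=w^{d-1}\nu'$ with $\deg w=e$ and $\deg\nu'=m(d-2)$, and $w\in A$ if $\nu$ is standard. There are $\binom{m(d-1)}m\leq(3d)^m$ choices for $\nu'$. Hence $h_\beta(j_0)\leq(3d)^m\#A$.

Put $j_1=\min\{j_0,D-j_0\}$. By symmetry, $h_\beta(j_1)=h_\beta(j_0)$, and $h_\beta$ attains its maximum at some $j$ with $j_1\leq j\leq D$. Lemma~\ref{lemm:density} gives
\[
r(\beta)\leq\frac{\dim R_D}{\dim R_{j_1}}\,h_\beta(j_1)\leq(D/j_1)^mh_\beta(j_0)\leq(2d)^m(3d)^m\#A. \qedhere
\]
\end{proof}

\subsection{Functionals of small rank}

\begin{prop}\label{prop:finite}
If $D\geq2r(\beta)$, then $\beta$ factors through $\rH^0(Z,\cO(D))$ for a finite subscheme $Z\subset\bP^m$ of length at most $r(\beta)$.
\end{prop}

\begin{proof}
We may assume that $r=r(\beta)\geq1$. By Theorem~\ref{theo:gotzmann}, the $r+1$ numbers $h_\beta(r),\dots,h_\beta(2r)$ are non-increasing. They lie in $\{1,\dots,r\}$, so $h_\beta(j)=h_\beta(j+1)$ for some $j$ with $r\leq j<2r$. Let $I'$ be the ideal generated by $I(\beta)_j$. By the same theorem, $I'$ defines a finite subscheme $Z$ of length $h_\beta(j)$, and $I'_D$ has codimension $h_\beta(j)$ in $R_D$. The forms of degree $D$ vanishing on $Z$ contain $I'_D$ and have the same codimension, so they coincide with $I'_D$. This space is killed by $\beta$.
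\end{proof}

\section{Geometry of the singular loci}

\noindent
{\bf Setup:}
For $e\geq1$ we put
\[
V=\rH^0(S,L^e),\qquad W=\rH^0(S,L^{de+a}),\qquad D=de+a-c_0 .
\]
To $\alpha\in W^\vee$ we attach the functionals $\beta_l\in R_D^\vee$ defined by $\beta_l(g)=\alpha(\omega_lg)$, and we set
\[
r(\alpha)=\max_{1\leq l\leq\gamma}r(\beta_l).
\]
For large $e$, condition \eqref{eq:range} holds, and $W=\sum_l\omega_lR_D$ by Serre vanishing. Then $\alpha\mapsto(\beta_l)_l$ is injective. So $r(\alpha)=0$ only for $\alpha=0$, and Proposition~\ref{prop:count} gives
\begin{equation}\label{eq:count}
\#\{\alpha\in W^\vee\mid r(\alpha)\leq r\}\leq q^{\gamma C_mr}.
\end{equation}

Let $G$ be a form of degree $d$ in $n'$ variables with coefficients in $\rH^0(S,L^a)$, and let $G_z$ be its fiber at $z\in S(\overline k)$. Then $\alpha\circ G$ is a form of degree $d$ on $V^{n'}$, and
\begin{equation}\label{eq:sing}
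x\in\Sing(\alpha\circ G)\iff\alpha\Big(\sum_ig_i\,\partial_iG(x)\Big)=0\text{ for all }g\in V^{n'}_{\overline k}.
\end{equation}

\begin{prop}\label{prop:singular}
Let $s\geq1$ be an integer. Assume one of the following:
\begin{enumerate}
\item $a=0$ and $c(G)\geq s$; or
\item $c(G_z)\geq s^{d-1}+m$ for every $z\in S(\overline k)$.
\end{enumerate}
Then for all sufficiently large $e$ and all $\alpha\in W^\vee$, we have
\[
c(\alpha\circ G)\geq\frac{s\,r(\alpha)}{(6d^2)^m}.
\]
In case (1) with $S=\bP^m$, this holds for every $e\geq\max\{1,2m(d-2)\}$.
\end{prop}

\begin{proof}
We work over $\overline k$. Choose $l$ with $r(\beta_l)=r(\alpha)$, let $A$ be the set attached to $\beta_l$ in Proposition~\ref{prop:powers}, and let $U\subset R_e\subset V$ be its span. It is enough to find a subspace of $V^{n'}$ of dimension $s\dim U$ which meets $\Sing(\alpha\circ G)$ only at the origin.

In case (1), choose an $s$-dimensional subspace $E\subset\overline k^{n'}$ meeting $\Sing(G)$ only at the origin. A nonzero $x\in U\otimes E$ has a leading term $w\otimes\zeta$, with $w\in A$ and $0\neq\zeta\in E$. Choose $i$ with $\partial_iG(\zeta)\neq0$. The leading monomial of $\partial_iG(x)$ is then $w^{d-1}$, which is standard. So $\partial_iG(x)\notin I(\beta_l)$, that is, $\alpha(\omega_lg\,\partial_iG(x))\neq0$ for some $g\in R_{e-c_0}$. By \eqref{eq:sing}, the subspace $U\otimes E$ has the required property. When $S=\bP^m$ we have $D=de$, and \eqref{eq:range} holds as soon as $e\geq2m(d-2)$. This gives the last assertion.

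In case (2), let $\Theta$ be the space of forms of degree $d-1$ on $\overline k^s$, so that $\dim\Theta\leq s^{d-1}$. We claim that for a general linear map $\varphi:\overline k^s\to\overline k^{n'}$, the forms $\partial_iG_z\circ\varphi$ span $\Theta$ for every $z$.

Fix $z$ and a nonzero $\theta\in\Theta^\vee$, and consider the cone of maps $\varphi$ with $\theta(\partial_iG_z\circ\varphi)=0$ for all $i$. Since the characteristic is $>d$, there is a linear form $\lambda$ on $\overline k^s$ with $\theta(\lambda^{d-1})\neq0$. The map $\lambda\otimes\zeta$ belongs to the cone only if $\zeta\in\Sing(G_z)$. Hence the cone has codimension at least $c(G_z)\geq s^{d-1}+m$. The pairs $(z,[\theta])$ form a variety of dimension at most $m+s^{d-1}-1$, so the claim follows.

Fix such a $\varphi$, independently of $e$. It is injective because the forms in $\Theta$ have no common nontrivial zero. The map of sheaves
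\[
\cO_S^{\oplus n'}\longrightarrow L^a\otimes\Theta,\qquad g\longmapsto\sum_ig_i\,(\partial_iG\circ\varphi)
\]
is surjective. By Serre vanishing, $V^{n'}\to\rH^0(S,L^{e+a})\otimes\Theta$ is surjective for large $e$. Now let $u=(u_1,\dots,u_s)\in U^s$, and suppose that $\varphi(u)\in\Sing(\alpha\circ G)$. By \eqref{eq:sing}, $\alpha$ kills $u_j^{d-1}\rH^0(S,L^{e+a})$ for each $j$, so $u_j^{d-1}\in I(\beta_l)$. If $u_j\neq0$, the leading monomial of $u_j^{d-1}$ is standard, which is impossible. Thus $\varphi(U^s)$ has the required property.
\end{proof}

We will apply this to the form obtained from $F$ by discarding $m+1$ variables.

\begin{lemm}\label{lemm:fibers}
Let $F$ define a smooth hypersurface fibration, and put $G=F(0,\dots,0,x_{m+2},\dots,x_n)$. For every $z\in S(\overline k)$ we have
\[
c(F_z)\geq n-m,\qquad c(G_z)\geq n-3m-2 .
\]
\end{lemm}

\begin{proof}
A nonzero vector in $\Sing(F_z)$ is a zero of $F_z$ by Euler's identity. Since $\cX$ is smooth, the $m$ derivatives of $F$ along $S$ at $z$ do not all vanish on this vector. These derivatives are homogeneous in $x$, so $\dim\Sing(F_z)\leq m$. The subset of $\Sing(G_z)$ cut out by the $m+1$ forms $\partial_1F_z,\dots,\partial_{m+1}F_z$ lies in $\Sing(F_z)$. So $\Sing(G_z)$ has dimension at most $2m+1$, in a space of dimension $n-m-1$.
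\end{proof}

\section{The circle method}

Throughout this section, $\cX\to S$ is a smooth hypersurface fibration with many variables, defined by $F$, and $e$ is sufficiently large. Implied constants do not depend on $e$ or on the parameter $\rho$ below.

\subsection{Minor arcs}

For $\alpha\in W^\vee$ put
\[
\mathsf E(\alpha)=q^{-2\gamma C_mr(\alpha)} .
\]
By \eqref{eq:count}, for every real $\rho\geq0$ we have
\begin{equation}\label{eq:tail}
\sum_{r(\alpha)>\rho}\mathsf E(\alpha)\leq\sum_{r>\rho}q^{-\gamma C_mr}=O(q^{-\rho}),
\qquad
\sum_{\alpha}\mathsf E(\alpha)=O(1).
\end{equation}

\begin{prop}\label{prop:minor}
Fix $x_1,\dots,x_{m+1}\in V$, a linear form $\lambda$ on $V^n$, and $\alpha\in W^\vee$. The average of
\[
\psi\big(\alpha(F(x))+\lambda(x)\big)
\]
over $(x_{m+2},\dots,x_n)\in V^{n-m-1}$ has absolute value at most $\mathsf E(\alpha)$.
\end{prop}

\begin{proof}
The phase is a polynomial of degree $\leq d$ with degree $d$ part $\alpha\circ G$, where $G$ is as in Lemma~\ref{lemm:fibers}. By that lemma, Proposition~\ref{prop:singular} applies to $G$ with $s=s_0$. Since
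\[
\frac{s_0}{2^{d-2}d^2(6d^2)^m}=4\gamma(m+1)(2m)^m=2\gamma C_m ,
\]
the bound follows from Lemma~\ref{lemm:weyl}(2).
\end{proof}

\subsection{Major arcs}

Let $\mathbb O=\prod_v\cO_v$, and give $\mathbb O^n$ and each $\cO_v^n$ the Haar probability measure. Let $\mathbb D$ be the space of $k$-linear functionals on $\mathbb O$ which factor through $\cO_Z$ for some finite subscheme $Z\subset S$. For $\xi\in\mathbb D$, let $\ell(\xi)$ be the least length of such a $Z$. Our trivializations of $L$ map $V$ and $W$ into $\mathbb O$, so $\xi$ induces a functional $\alpha_\xi\in W^\vee$.

\begin{lemm}\label{lemm:major}
\begin{enumerate}
\item The map $\xi\mapsto\alpha_\xi$ is injective on $\{\xi\mid\ell(\xi)\leq e/3\}$.
\item If $r(\alpha)\leq e/(3\gamma^2)$, then $\alpha=\alpha_\xi$ for some $\xi$ with $\ell(\xi)\leq\gamma^2r(\alpha)$.
\item If $\ell(\xi)\leq e/3$, then $r(\alpha_\xi)\geq\ell(\xi)/\gamma^2$.
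\end{enumerate}
\end{lemm}

\begin{proof}
(1) The difference of two such functionals factors through a subscheme of length $\leq2e/3$, so this follows from Lemma~\ref{lemm:separation}.

(2) Apply Proposition~\ref{prop:finite} to each $\beta_l$ and take the union of the resulting subschemes. We obtain $Z\subset\bP^m$ of length $\leq\gamma r(\alpha)$ such that the functional $(\beta_l)_l$ on $R_D^{\oplus\gamma}$ factors through $\rH^0(Z,\cO(D))^{\oplus\gamma}$.

Let $\mathcal K$ be the kernel of \eqref{eq:generators}, and fix $c_1$ such that $\mathcal K(c_1)$ is globally generated. The functional $(\beta_l)_l$ kills $\rH^0(\bP^m,\mathcal K(de+a))$. For large $e$ we have $de+a\geq c_1+\len Z$, so this space surjects onto the sections of $\mathcal K(de+a)\otimes\cO_Z$. By right exactness of the tensor product, our functional descends to the sections of $(\pi_*\cO_S)(de+a)\otimes\cO_Z$. In other words, $\alpha$ factors through $\pi^{-1}(Z)$, which has length at most $\gamma\len Z\leq\gamma^2r(\alpha)$.

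(3) Otherwise (2) gives $\xi'$ with $\alpha_{\xi'}=\alpha_\xi$ and $\ell(\xi')<\ell(\xi)$, contradicting (1).
\end{proof}

Let $\Omega=\prod_v\Omega_v\subset\mathbb O^n$, where each $\Omega_v\subset\cO_v^n$ is compact and open, and $\Omega_v=\cO_v^n$ for all but finitely many $v$. Define
\begin{align*}
\mathsf N(e,\Omega)&=\#\{x\in V^n\mid F(x)=0,\ x\in\Omega\},\\
\sigma_v(\Omega_v)&=\lim_{i\to\infty}\#(\cO_v/\mathfrak m_v^i)\cdot\mathrm{vol}\{x\in\Omega_v\mid F(x)\in\mathfrak m_v^i\}.
\end{align*}
Thus $\sigma_v(\cO_v^n)=\sigma_v$.

\begin{theo}\label{theo:circle}
The limits $\sigma_v(\Omega_v)$ exist, the sum $\sum_v|\sigma_v(\Omega_v)-1|$ is finite, and
\[
\mathsf N(e,\Omega)=q^{\mu(e)}\Big(\prod_v\sigma_v(\Omega_v)+O_\Omega\big(q^{-e/(3\gamma^2)}\big)\Big).
\]
\end{theo}

\begin{proof}
For $\alpha\in W^\vee$ and $\xi\in\mathbb D$, put
\[
T(\alpha)=\frac1{\#V^n}\sum_{x\in V^n,\,x\in\Omega}\psi(\alpha(F(x))),
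\qquad
T_{\mathrm{loc}}(\xi)=\int_\Omega\psi(\xi(F(x)))\,dx .
\]
The second quantity does not depend on $e$. By orthogonality,
\[
\mathsf N(e,\Omega)=q^{\mu(e)}\sum_{\alpha\in W^\vee}T(\alpha).
\]
Membership in $\Omega$ depends only on the restriction of $x$ to a fixed finite subscheme $Z_0$. Expanding the indicator function of $\Omega$ in additive characters of $\cO_{Z_0}^n$ and applying Proposition~\ref{prop:minor}, we get $T(\alpha)=O_\Omega(\mathsf E(\alpha))$.

If $\xi$ factors through a subscheme $Z$ of length $\leq e/3$, then for large $e$ the space $V$ surjects onto the sections of $L^e$ over $Z\cup Z_0$, by Lemma~\ref{lemm:separation}. Hence $T(\alpha_\xi)=T_{\mathrm{loc}}(\xi)$. Now Lemma~\ref{lemm:major}(1), (2) and \eqref{eq:tail} give
\begin{equation}\label{eq:truncated}
\sum_\alpha T(\alpha)=\sum_{\ell(\xi)\leq e/3}T_{\mathrm{loc}}(\xi)+O_\Omega\big(q^{-e/(3\gamma^2)}\big).
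\end{equation}
Similarly, Lemma~\ref{lemm:major}(1), (3) and \eqref{eq:tail} give
\[
\sum_{\rho<\ell(\xi)\leq e/3}|T_{\mathrm{loc}}(\xi)|\leq\sum_{r(\alpha)>\rho/\gamma^2}|T(\alpha)|=O_\Omega\big(q^{-\rho/\gamma^2}\big).
\]
Letting $e\to\infty$ in this inequality, we find that $\sum_{\xi\in\mathbb D}T_{\mathrm{loc}}(\xi)$ converges absolutely, and that the terms with $\ell(\xi)>\rho$ contribute $O_\Omega(q^{-\rho/\gamma^2})$. So we may extend the sum in \eqref{eq:truncated} to all of $\mathbb D$.

Finally, $\mathbb D=\bigoplus_v\mathbb D_v$, where $\mathbb D_v=\bigcup_i(\cO_v/\mathfrak m_v^i)^\vee$, and $T_{\mathrm{loc}}$ is a product of local integrals. By orthogonality,
\[
\sum_{\xi\in(\cO_v/\mathfrak m_v^i)^\vee}\int_{\Omega_v}\psi(\xi(F(x)))\,dx=\#(\cO_v/\mathfrak m_v^i)\cdot\mathrm{vol}\{x\in\Omega_v\mid F(x)\in\mathfrak m_v^i\}.
\]
If $\Omega\neq\emptyset$, absolute convergence therefore gives the first two assertions and the identity $\sum_\xi T_{\mathrm{loc}}(\xi)=\prod_v\sigma_v(\Omega_v)$. If some $\Omega_v$ is empty, both sides of this identity vanish, and the first two assertions follow on replacing each empty factor by $\cO_v^n$.
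\end{proof}

\subsection{Base points}

A \emph{base point} of $x\in V^n$ is a closed point of $S$ at which all the $x_i$ vanish.

\begin{prop}\label{prop:base}
For $\rho\geq0$, the number of $x\in V^n$ with $F(x)=0$ which have a base point of degree $>\rho$ is
\[
O\big(q^{\mu(e)}(q^{-\rho}+e^mq^{-e})\big).
\]
\end{prop}

\begin{proof}
By orthogonality, Proposition~\ref{prop:minor} and \eqref{eq:tail}, any given $(x_1,\dots,x_{m+1})\in V^{m+1}$ extends to $O(q^{\mu(e)}/\#V^{m+1})$ solutions. So it suffices to show that $m+1$ independent uniformly random elements of $V$ have a common zero of degree $>\rho$ with probability $O(q^{-\rho}+e^mq^{-e})$.

By Lemma~\ref{lemm:separation}, a closed point of degree $\delta\leq e-c_0$ is a common zero with probability $q^{-(m+1)\delta}$. There are $O(q^{m\delta})$ closed points of degree $\delta$. Hence the range $\rho<\delta\leq e-c_0$ contributes $O(q^{-\rho})$.

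Call an integral closed subscheme $Y\subset S$ \emph{large} if it has positive dimension or is a closed point of degree $>e-c_0$. Such a $Y$ contains $e-c_0$ distinct geometric points. By Lemma~\ref{lemm:separation}, a random element of $V$ vanishes on $Y$ with probability at most $q^{c_0-e}$. Suppose that $x_1,\dots,x_i$, where $0\leq i\leq m$, cut out a scheme of pure dimension $m-i$. By B\'ezout's theorem it has $O(e^i)$ irreducible components, so $x_{i+1}$ vanishes on one of its large components with probability $O(e^iq^{-e})$. If this does not happen and $i<m$, the next intersection has pure dimension $m-i-1$. If it does not happen and $i=m$, no common zero of degree $>e-c_0$ remains. Summing over $i$ finishes the proof.
\end{proof}

\subsection{Local densities}

Let $\Omega_v^{\mathrm{pr}}\subset\cO_v^n$ be the set of vectors which are nonzero modulo $\mathfrak m_v$.

\begin{lemm}\label{lemm:local}
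We have $\sigma_v(\Omega_v^{\mathrm{pr}})=\tau_v$ and $|\tau_v-1|\leq2q_v^{-m-2}$. The products $\prod_v\tau_v$ and $\prod_v\sigma_v$ converge absolutely to positive numbers.
\end{lemm}

\begin{proof}
Let $\overline x\in k(v)^n$ be a nonzero solution of the reduction $F_v=0$. If $\overline x\in\Sing(F_v)$, then the class of $F(x)$ in $\mathfrak m_v/\mathfrak m_v^2$ is the same for every lift $x$ of $\overline x$. This class is nonzero since $\cX$ is smooth, so $\overline x$ contributes nothing to $\sigma_v(\Omega_v^{\mathrm{pr}})$. If $\overline x\notin\Sing(F_v)$, it contributes $q_v^{1-n}$ by Hensel's lemma. There are $(q_v-1)\#\cX_v^{\mathrm{sm}}(k(v))$ such vectors, which proves the first identity.

By Lemma~\ref{lemm:fibers}, $c(F_v)\geq s_0\geq2^{d-2}d^2(m+3)$. We apply Lemma~\ref{lemm:weyl} over $k(v)$. By orthogonality, the proportion of zeros of $F_v$ in $k(v)^n$ differs from $q_v^{-1}$ by at most $q_v^{-m-3}$. The proportion of vectors in $\Sing(F_v)$ is also at most $q_v^{-m-3}$. This gives the bound for $|\tau_v-1|$. In particular $\tau_v>0$ and $\sum_v|\tau_v-1|<\infty$. Finally $\sigma_v\geq\tau_v>0$, and $\sum_v|\sigma_v-1|<\infty$ by Theorem~\ref{theo:circle}.
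\end{proof}

\section{Main results}

We now prove the three theorems of the introduction.

\begin{proof}[Proof of Theorem~\ref{theo:points}]
Here $\gamma=1$. By Theorem~\ref{theo:circle}, the equation $F(x)=0$ has
\[
q^{\mu(e)}\Big(\prod_v\sigma_v+O(q^{-e/3})\Big)
\]
solutions in $R_e^n$. Suppose that $x=0$ or that its coordinates have a nonconstant common factor. Since $m\geq2$, their common zero locus has positive dimension, so $x$ has base points of arbitrarily large degree. By Proposition~\ref{prop:base} with $\rho=e$, these solutions are absorbed by the error term. The remaining solutions represent each point of height $e$ exactly $q-1$ times.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sections}]
Let $\mathsf M(e)$ be the number of solutions $x\in V^n$ without base points, so that
\[
\mathsf M(e)=(q-1)\,\#\Sec(\cX/S,e)(k).
\]
Fix $\rho$. Let $\Omega_v=\Omega_v^{\mathrm{pr}}$ if $\deg v\leq\rho$, and let $\Omega_v=\cO_v^n$ otherwise. Proposition~\ref{prop:base} gives
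\[
\mathsf N(e,\Omega)-\mathsf M(e)=O\big(q^{\mu(e)}(q^{-\rho}+e^mq^{-e})\big),
\]
with an implied constant independent of $\rho$. By Theorem~\ref{theo:circle} and Lemma~\ref{lemm:local},
\[
\limsup_{e\to\infty}\Big|\frac{\mathsf M(e)}{q^{\mu(e)}}-\prod_{\deg v\leq\rho}\tau_v\prod_{\deg v>\rho}\sigma_v\Big|=O(q^{-\rho}).
\]
As $\rho\to\infty$, the product tends to $\prod_v\tau_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:geometry}]
Fix $e\geq1$ and let $F$ define $X$. Let $Y$ be the affine scheme of $n$-tuples $x$ of forms of degree $e$ on $\bP^m$ with $F(x)=0$. It is cut out by $\binom{de+m}m$ equations in a space of dimension $n\binom{e+m}m$, so all its components have dimension at least $\mu(e)$. We claim that $Y$ is geometrically irreducible of dimension $\mu(e)$.

This property is constructible on the scheme of smooth forms of degree $d$ in $n$ variables over $\mathbb Z[1/d!]$. A nonempty constructible subset of that scheme contains a closed point. So we may assume that $F$ is defined over a finite field of characteristic $>d$. Let $\bF_q$ run over the finite extensions of this field, with implied constants now independent of $q$. By orthogonality and Theorem~\ref{theo:katz},
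\begin{equation}\label{eq:largeq}
\frac{\#Y(\bF_q)}{q^{\mu(e)}}=1+O\Big(\sum_{0\neq\alpha\in R_{de}^\vee}q^{-c(\alpha\circ F)/2}\Big).
\end{equation}

Suppose that $e\geq2m(d-2)$. We apply Proposition~\ref{prop:singular} with $G=F$ and $s=n$, together with Proposition~\ref{prop:count}(1). The sum in \eqref{eq:largeq} is
\[
O\Big(\sum_{r\geq1}q^{\,2^mr-nr/(2(6d^2)^m)}\Big),
\]
which tends to $0$ as $q\to\infty$ because $n>2(12d^2)^m$.

Suppose that $e<2m(d-2)$. Then $\dim R_{de}\leq\binom{2md^2}m\leq(6d^2)^m$. Since the characteristic is $>d$, the $d$-th powers of elements of $R_e$ span $R_{de}$. So for $\alpha\neq0$ there is $u\in R_e$ with $\alpha(u^d)\neq0$. By \eqref{eq:sing} and the smoothness of $X$, the subspace $u\otimes\overline k^n$ meets $\Sing(\alpha\circ F)$ only at the origin. Thus $c(\alpha\circ F)\geq n$, and the sum in \eqref{eq:largeq} is at most $q^{(6d^2)^m-n/2}$. This also tends to $0$.

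In both cases $\#Y(\bF_q)\sim q^{\mu(e)}$. By the Lang--Weil estimates \cite{LW}, $Y$ has dimension $\mu(e)$ and exactly one geometric component of that dimension. This proves the claim, and it shows that $Y$ is a complete intersection.

The scheme $\Mor_e(\bP^m,X)$ is the open subscheme of the projectivization of $Y$ consisting of tuples without base points. It remains to see that it is nonempty. Suppose that $F$ vanishes on a vector subspace of dimension $i\leq m$. For $F$ to vanish on the span of this subspace and one more vector, that vector must satisfy $\binom{d-1+i}{i}\leq d^m$ homogeneous equations of positive degree. Since $n-m>d^m$, these equations have a nonzero solution in any complementary subspace. By induction $X$ contains a linear $\bP^m$. Composing its inclusion with $(y_0:\dots:y_m)\mapsto(y_0^e:\dots:y_m^e)$ gives a point of $\Mor_e(\bP^m,X)$.
\end{proof}

\end{document}
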